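\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Do}{\mathsf{D}}
\newcommand{\Dom}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Maximal regularity of gradient flows]{On the maximal regularity of gradient flows and its applications to degenerate parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove maximal $L^p$-regularity, for all $1<p<\infty$, for the gradient flow of an arbitrary convex functional on a Hilbert space. For nonlinear Dirichlet forms we prove maximal $L^p(L^q)$-regularity for all $1<p,q<\infty$, and a weak type $(1,1)$ estimate with constant one. These are nonlinear versions of the theorems of de Simon and Lamberton; the case $p=q=2$ is due to Brezis. Power weights in time are allowed, and the admissible initial values are characterized. The proofs split the solution into a nonlinear time mean and an oscillation. The results apply to the parabolic $r$-Laplace equation, the total variation flow and the Stefan problem.
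\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a proper, convex and lower semicontinuous functional on a real Hilbert space $H$. A basic question about the gradient flow
\begin{equation}\label{eq:flow}
u'+\partial\varphi(u)\ni f,\qquad u(0)=u_0,
\end{equation}
is whether it has \emph{maximal regularity}, that is, whether both terms on the left are as integrable as $f$. If $\varphi$ is a nonnegative quadratic form and $u_0=0$, there are two classical answers:
\begin{enumerate}[{\rm (a)}]
\item $f\in L^p(\R_+;H)$ implies $u'\in L^p(\R_+;H)$ for all $p\in(1,\infty)$ (de Simon \cite{dS}).
\item If $\varphi$ is a Dirichlet form on $L^2(S)$, then $f\in L^p(\R_+;L^q(S))$ implies $u'\in L^p(\R_+;L^q(S))$ for all $p,q\in(1,\infty)$ (Lamberton \cite{Lam}).
\end{enumerate}
Brezis \cite{Br71,Br73} showed in 1971 that linearity is not needed if $p=q=2$.

The model case is the parabolic $r$-Laplace equation on an open set $\Dom\subseteq\R^d$:
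\begin{equation}\label{eq:rLap}
\left\{\begin{array}{ll}
\partial_t u-\operatorname{div}(|\nabla u|^{r-2}\nabla u)=f, & \text{on $\R_+\times\Dom$,}\\
u=0, & \text{on $\R_+\times\partial\Dom$ and on $\{0\}\times\Dom$.}
\end{array}\right.
\end{equation}
For equations of this type there is a Calder\'on--Zygmund theory for $\nabla u$ (see \cite{AM}), but much less is known about $\partial_t u$. If $f\in L^2$, then $\partial_t u\in L^2$, and Cianchi and Maz'ya \cite{CM20} obtained sharp second order estimates in this case. The further estimates for $\partial_t u$ in \cite{BC81,FS} require smoothness of $f$ in time. This leads to the following question.

\begin{problem}[Nonlinear maximal regularity]\label{pro:MR}
Let $p,q\in(1,\infty)$.
\begin{enumerate}[{\rm (1)}]
\item Does {\rm (a)} hold for every convex $\varphi$?
\item Does {\rm (b)} hold for nonlinear Dirichlet forms, and in particular for \eqref{eq:rLap}?
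\item Which initial values are admissible?
\end{enumerate}
\end{problem}

To the best of our knowledge only the case $p=q=2$ has been settled, both for general $\varphi$ and for \eqref{eq:rLap} with $r\neq2$. The linear proofs rely on Fourier multipliers, dilations and duality, which have no counterpart here. Linearizing \eqref{eq:flow} gives coefficients that are merely measurable in time, and for such problems maximal regularity fails (see \cite{BMV}).

In this paper we solve Problem \ref{pro:MR} for all $p$ and $q$. Let $(S,\nu)$ be a $\sigma$-finite measure space. We call a convex lower semicontinuous $\varphi:L^2(S)\to[0,\infty]$ with $\varphi(0)=0$ a \emph{Dirichlet functional} if
\begin{equation}\label{eq:BP}
\varphi\big(u-\beta(u-v)\big)+\varphi\big(v+\beta(u-v)\big)\leq\varphi(u)+\varphi(v)
\end{equation}
for all $u,v\in L^2(S)$ and all nondecreasing $1$-Lipschitz $\beta:\R\to\R$ with $\beta(0)=0$. This is the usual nonlinear version of the Beurling--Deny conditions (see \cite{BP,BC91,CG}). We consider two settings:
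\begin{itemize}
\item[(H)] $X=H$, $q=2$, and $A=\partial\varphi$ for a proper, convex and lower semicontinuous $\varphi$;
\item[(D)] $X=L^q(S)$ with $q\in(1,\infty)$, and $A$ is the $L^q$-realization of $\partial\varphi$ for a Dirichlet functional $\varphi$ (see Subsection \ref{ss:Dir}).
\end{itemize}
For $x\in X$, $\theta\in(0,1)$ and a fixed $T\in(0,\infty]$ set
\[
K(\sigma,x):=\inf_{(y,\eta)\in A}\big(\|x-y\|+\sigma\|\eta\|\big),\qquad
[x]_{\theta,p}:=\Big(\int_0^T\big(\sigma^{-\theta}K(\sigma,x)\big)^p\,\frac{d\sigma}{\sigma}\Big)^{1/p}.
\]
The condition $[x]_{\theta,p}<\infty$ defines the nonlinear real interpolation classes of \cite{DB}; see also \cite{CSS}.

\begin{theorem}\label{t:main}
Assume {\rm (H)} or {\rm (D)}. Let $p\in(1,\infty)$, $\gamma\in(-1,p-1)$, $T\in(0,\infty]$, and set $\theta=1-\frac{1+\gamma}{p}$ and $E=L^p(0,T,t^\gamma dt;X)$. Let $f\in E$, $u_0\in\overline{\Do(A)}$, and let $u$ be the mild solution of $u'+Au\ni f$, $u(0)=u_0$. Then $u'\in E$ if and only if $[u_0]_{\theta,p}<\infty$. In this case $\xi:=f-u'\in Au$ a.e., and
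\begin{equation}\label{eq:main}
\|u'\|_E+\|\xi\|_E\eqsim\|f\|_E+[u_0]_{\theta,p}.
\end{equation}
Moreover, if $T=\infty$ and $\gamma\geq0$, then
\begin{equation}\label{eq:maintrace}
\sup_{t\geq0}\,[u(t)]_{\theta,p}+\sup_{t>0}\,t^{\gamma/p}[u(t)]_{1-\frac1p,p}\lesssim\|f\|_E+[u_0]_{\theta,p}.
\end{equation}
The constants depend only on $p$, $q$ and $\gamma$.
\end{theorem}

Here $u'\in E$ includes the statement that $u$ is locally absolutely continuous on $[0,T)$. At $p=q=1$ the following holds.

\begin{theorem}\label{t:weak}
Let $\varphi$ be a Dirichlet functional, $u_0=0$ and $f\in (L^1\cap L^2)(\R_+\times S)$. Then the solution of \eqref{eq:flow} satisfies
\[
(dt\otimes\nu)\big(\{|u'|>\lambda\}\big)\leq\lambda^{-1}\|f\|_{L^1(\R_+\times S)},\qquad\lambda>0.
\]
\end{theorem}

The choice $\varphi=0$ shows that the constant $1$ is optimal.

Our method resembles the proof of the trace embedding by Agresti, Lindemulder and Veraar \cite[Section 4]{ALV}. They split a function into its mean over a time interval of length $\sigma$ and an oscillation, measure the two parts in different norms, and integrate over $\sigma$. Since no operator or semigroup enters, the argument can be adapted to nonlinear problems.

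One linear mean of length $\sigma$ is the solution of $v'=(u-v)/\sigma$. We use instead
\[
v'=\lambda\,\mathrm{sign}(u-v),
\]
a mean with speed at most $\lambda$ whose length adapts to each point of $\R_+\times S$. Since $v'$ is a monotone function of $u-v$, condition \eqref{eq:BP} makes it a good test function. This controls the mean in $L^2$ and the oscillation in $L^1$, and integration over $\lambda$ gives the case $q<2$. A mean that looks forward in time gives the case $q>2$. The argument of \cite{ALV} is used in Section \ref{s:trace}, where it gives the weights and the initial values.

Some other ingredients have well-known relatives. Means of bounded speed are a form of Lipschitz truncation \cite{AF} and of Riesz's rising sun construction. Linear time means were used as test functions by Landes \cite{Lan}, and the way in which we use monotonicity resembles Hilpert's inequality for hysteresis operators \cite{Hil}. Level set arguments for nonlinear equations are familiar from \cite{CP}. For the Riesz transforms, a dimension-free weak type estimate was recently obtained in \cite{OSS}.

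\medskip

Overview:
\begin{itemize}
\item Section \ref{s:prel} contains background on accretive operators and two comparison lemmas.
\item In Section \ref{s:means} we use nonlinear means to treat $p=q$ in discrete time.
\item In Section \ref{s:extra} we extrapolate to all $p$.
\item In Section \ref{s:trace} we pass to continuous time and prove Theorems \ref{t:main} and \ref{t:weak}.
\item Section \ref{s:appl} contains applications.
\end{itemize}

\subsubsection*{Notation}
All spaces are real and $\R_+=(0,\infty)$. We write $\|\cdot\|$ for the norm of $X$, $\|\cdot\|_q$ for the norm of $L^q(S)$, and $\ip{\cdot}{\cdot}$ for the inner product of $H$ or $L^2(S)$. For a sequence $f=(f_n)_{n=1}^N$ we put $\|f\|_{\ell^p(X)}=(\sum_{n=1}^N\|f_n\|^p)^{1/p}$. Sums without limits run over $n=1,\dots,N$. Constants in $\lesssim$, $\eqsim$ and $O(\cdot)$ depend only on $p,q,\gamma$.

\section{Preliminaries}\label{s:prel}

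\subsection{Accretive operators and the implicit scheme}\label{ss:accr}
An operator $A\subseteq X\times X$ is \emph{$m$-accretive} if $J_\sigma=(I+\sigma A)^{-1}$ is an everywhere defined contraction for all $\sigma>0$. A \emph{discrete solution} with forcing $(f_n)_{n\geq1}$ is a sequence $(u_n)_{n\geq 0}$ with $u_n=J_1(u_{n-1}+f_n)$. Equivalently,
\begin{equation}\label{eq:scheme}
d_n+\xi_n=f_n,\qquad\text{where }d_n:=u_n-u_{n-1}\text{ and }\xi_n\in Au_n.
\end{equation}
Whenever $\xi_0$ appears, it is assumed that $(u_0,\xi_0)\in A$. Two discrete solutions satisfy
\begin{equation}\label{eq:contr}
\|u_n-\wt u_n\|\leq\|u_{n-1}-\wt u_{n-1}+f_n-\wt f_n\|.
\end{equation}
If $(y,\eta)\in A$, then the constant sequence $y$ is a discrete solution with forcing $\eta$.

We use the following standard facts (see \cite[Chapter 4]{Bar}). Let $T<\infty$, $u_0\in\overline{\Do(A)}$, $f\in L^1(0,T;X)$ and $\tau=T/N$. Consider the discrete solution for $\tau A$ with initial value $u_0$ and forcing $f_n=\int_{(n-1)\tau}^{n\tau}f\,dt$. Let $u_\tau$ be the piecewise affine function with $u_\tau(n\tau)=u_n$. As $N\to\infty$, $u_\tau$ converges uniformly to a function $u:[0,T]\to\overline{\Do(A)}$, the \emph{mild solution}. Its restriction to a subinterval is again a mild solution. For $(y,\eta)\in A$ one has
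\begin{equation}\label{eq:contrc}
\|u(t)-y\|\leq\|u_0-y\|+t\|\eta\|+\int_0^t\|f\|\,ds.
\end{equation}
If $u\in W^{1,1}(a,b;X)$, then $f-u'\in Au$ a.e.\ on $(a,b)$.

\subsection{Dirichlet functionals}\label{ss:Dir}
Let $\varphi$ be a Dirichlet functional and $Y=L^2(S)\cap L^q(S)$. The resolvents of $\partial\varphi$ fix $0$ and are contractive for $\|\cdot\|_q$ (see \cite{BC91}). Hence the closure $A$ of $\partial\varphi\cap(Y\times Y)$ in $L^q(S)\times L^q(S)$ is $m$-accretive in $L^q(S)$. This is the operator in (D).

By \eqref{eq:contr}, it suffices to prove $L^q$-estimates for finite discrete solutions when $u_0,\xi_0,f_n\in Y$. In that case $u_n,\xi_n\in Y$ and $\xi_n\in\partial\varphi(u_n)$ for all $n$. Note that $\tau\varphi$ for $\tau>0$, and $u\mapsto\varphi(-u)$, are again Dirichlet functionals.

\subsection{Two comparison lemmas}
In this subsection $A$ is $m$-accretive and $(u_n)$ is a discrete solution with forcing $(f_n)$. The first lemma replaces subtraction of initial values, which is not available for nonlinear equations.

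\begin{lemma}[Merging]\label{l:merge}
Let $y\in X$ and let $\sigma\geq1$ be an integer. There is a discrete solution $(\wt u_n)$ with $\wt u_0=y$ and forcing $f_n+r_n$ such that $\wt u_n=u_n$ for $n\geq\sigma$, $r_n=0$ for $n>\sigma$, and $\|r_n\|\leq\|u_0-y\|/\sigma$ for all $n$.
\end{lemma}

\begin{proof}
For $n\leq\sigma$ take $r_n=(u_{n-1}-\wt u_{n-1})/(\sigma-n+1)$. By \eqref{eq:contr} and induction, $\|u_n-\wt u_n\|\leq(1-\frac n\sigma)\|u_0-y\|$ for $n\leq\sigma$.
\end{proof}

The second lemma compares the resolvent with a mean velocity, in the spirit of \cite{KN}.

\begin{lemma}\label{l:res}
Let $\sigma\geq1$, $y=J_\sigma u_0$ and $\eta=(u_0-y)/\sigma\in Ay$. Then for every integer $h\geq1$,
\[
\|\eta\|\leq\frac{\|u_h-u_0\|}{h}+\frac1h\sum_{n=1}^h\|f_n\|+\frac2\sigma\max_{0\leq n<h}\|u_n-u_0\|.
\]
\end{lemma}

\begin{proof}
We have $u_{n-1}-y-\eta=(1-\frac1\sigma)(u_{n-1}-y)+\frac1\sigma(u_{n-1}-u_0)$ and $\|u_{n-1}-y\|\geq\sigma\|\eta\|-\|u_{n-1}-u_0\|$. Applying \eqref{eq:contr} with the constant solution $y$ therefore gives
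\[
\|u_n-y\|\leq\|u_{n-1}-y\|-\|\eta\|+\|f_n\|+\tfrac2\sigma\|u_{n-1}-u_0\|.
\]
Sum over $n\leq h$ and use $\|u_0-y\|-\|u_h-y\|\leq\|u_h-u_0\|$.
\end{proof}

\section{Means with bounded speed}\label{s:means}

In this section we prove the discrete estimate for $p=q$. It is essential for Section \ref{s:extra} that the constant in front of the initial velocity can be taken close to $1$.

\begin{definition}
An $m$-accretive operator $A$ has property $(M_q)$ if for every $\eps>0$ there is a constant $C_\eps$ such that for all $N\geq1$ and all discrete solutions,
\[
\|d\|_{\ell^q(X)}\leq(1+\eps)N^{1/q}\|\xi_0\|+C_\eps\|f\|_{\ell^q(X)}.
\]
\end{definition}

\begin{theorem}\label{t:Mq}
In both settings {\rm (H)} and {\rm (D)}, $A$ has property $(M_q)$, with $C_\eps$ depending only on $\eps$ and $q$.
\end{theorem}

For $q=2$ this is the classical energy estimate. By convexity,
\begin{equation}\label{eq:energy}
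\sum\ip{\xi_n}{d_n}\geq\varphi(u_N)-\varphi(u_0)\geq\sum\ip{\xi_0}{d_n}.
\end{equation}
Thus $\sum\|d_n\|^2\leq\sum\ip{f_n-\xi_0}{d_n}$, and $(M_2)$ follows with $C_\eps=1$. In the rest of this section $\varphi$ is a Dirichlet functional and $u_0,\xi_0,f_n\in Y$.

\subsection{The forward mean}

\begin{proof}[Proof of Theorem \ref{t:Mq} for $q>2$]
Fix $\lambda>0$. Define the mean $v$ and the oscillation $w$ by
\[
v_N=u_N,\qquad v_{n-1}=\max\{u_{n-1},v_n-\lambda\},\qquad w_n=v_n-u_n\geq0.
\]
Put $b_n=w_{n-1}-w_n$. Since $w_{n-1}=(w_n+d_n-\lambda)_+$, we have $b_n=\max\{d_n-\lambda,-w_n\}$. Hence, pointwise on $S$,
\begin{equation}\label{eq:bn}
(d_n-\lambda)b_n\geq b_n^2,\qquad |b_n|\geq(d_n-\lambda)_+,\qquad\sum b_n=w_0.
\end{equation}
Iterating the recursion gives $w_{n-1}=\max_{n\leq k\leq N}\big(\sum_{j=n}^k(d_j-\lambda)\big)_+$. In particular all $w_n$ vanish outside a set of finite measure. Let
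\[
M_n=\max_{n\leq k\leq N}\frac1{k-n+1}\sum_{j=n}^k|d_j|,\qquad M_{N+1}=0,\qquad m_n=\max\{M_n,M_{n+1}\}.
\]
Then $b_n=0$ on $\{m_n\leq\lambda\}$. By the Hardy--Littlewood inequality, $\|m\|_{\ell^q(L^q)}\lesssim\|d\|_{\ell^q(L^q)}$.

\textit{Step 1: An estimate at level $\lambda$.}
Let $\beta(s)=\min\{s,\lambda\}$. Then $v_n-\beta(v_n-u_{n-1})=v_{n-1}$ and $u_{n-1}+\beta(v_n-u_{n-1})=u_n-b_n$. So \eqref{eq:BP} for the pair $(v_n,u_{n-1})$ reads
\[
\varphi(v_{n-1})+\varphi(u_n-b_n)\leq\varphi(v_n)+\varphi(u_{n-1}).
\]
By backward induction all terms are finite. Insert $\varphi(u_n-b_n)\geq\varphi(u_n)-\ip{\xi_n}{b_n}$ and sum over $n$. Since $v_N=u_N$, we obtain
\[
\ip{\xi_0}{w_0}\leq\varphi(v_0)-\varphi(u_0)\leq\sum\ip{\xi_n}{b_n}=\sum\ip{f_n-d_n}{b_n}.
\]
Together with \eqref{eq:bn} and $w_0\geq0$ this gives
\[
\sum\|b_n\|_2^2\leq\sum\ip{f_n}{b_n}+\int_S(-\xi_0-\lambda)w_0\,d\nu
\leq\sum\ip{|f_n|\mathbf 1_{\{m_n>\lambda\}}+(-\xi_0-\lambda)_+}{|b_n|}.
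\]
By the Cauchy--Schwarz inequality and \eqref{eq:bn},
\[
\|(d-\lambda)_+\|_{\ell^2(L^2)}\leq\|f\mathbf 1_{\{m>\lambda\}}\|_{\ell^2(L^2)}+N^{1/2}\|(-\xi_0-\lambda)_+\|_2.
\]
The same estimate holds for $(-u_n)$, which is a discrete solution for $\varphi(-\,\cdot)$. By the triangle inequality in $\R^2$ the two estimates combine to
\begin{equation}\label{eq:level}
\|(|d|-\lambda)_+\|_{\ell^2(L^2)}\leq\sqrt2\,\|f\mathbf 1_{\{m>\lambda\}}\|_{\ell^2(L^2)}+N^{1/2}\|(|\xi_0|-\lambda)_+\|_2.
\end{equation}

\textit{Step 2: Integration over $\lambda$.}
Take norms in $L^2(\R_+,\lambda^{q-3}d\lambda)$ in \eqref{eq:level}. We have $\int_0^\infty(|s|-\lambda)_+^2\lambda^{q-3}d\lambda=B_q|s|^q$ with $B_q\in(0,\infty)$, and the same constant appears in the first and the last term. Put $a=\|d\|_{\ell^q(L^q)}<\infty$ and $a_0=N^{1/q}\|\xi_0\|_q$. By H\"older's inequality,
\[
a^{q/2}\leq C\Big(\sum\int_S f_n^2m_n^{q-2}\,d\nu\Big)^{1/2}+a_0^{q/2}\leq C'\|f\|_{\ell^q(L^q)}\,a^{q/2-1}+a_0^{q/2}.
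\]
Distinguishing the cases $a\leq a_0$ and $a>a_0$, we find $a\leq a_0+C'\|f\|_{\ell^q(L^q)}$.
\end{proof}

\subsection{The backward mean}
Fix $\lambda>0$ and let $T_\lambda(s)=\max\{-\lambda,\min\{s,\lambda\}\}$. We now define the mean and the oscillation by
\[
v_0=u_0,\qquad e_n=T_\lambda(u_n-v_{n-1}),\qquad v_n=v_{n-1}+e_n,\qquad w_n=u_n-v_n.
\]
Then $w_0=0$ and, pointwise on $S$,
\begin{equation}\label{eq:wn}
d_n=e_n+w_n-w_{n-1},\qquad |e_n|\leq\lambda,\qquad w_ne_n=\lambda|w_n|.
\end{equation}
In particular, $w_n=0$ wherever $|e_n|<\lambda$. Set
\[
s_n:=\lambda|w_{n-1}|-w_{n-1}e_n\geq(\lambda-|e_n|)|w_{n-1}|\geq0,\qquad F_n:=f_n-\xi_0.
\]

\begin{lemma}\label{l:back}
One has
\[
\int_S\Big(\sum(e_n^2+s_n)+\lambda|w_N|\Big)d\nu\leq\sum\ip{F_n}{e_n}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:BP} to the pair $(u_n,v_{n-1})$ with $\beta=T_\lambda$. This gives $\varphi(u_n-e_n)+\varphi(v_n)\leq\varphi(u_n)+\varphi(v_{n-1})$. By induction all terms are finite, and therefore $\varphi(v_n)-\varphi(v_{n-1})\leq\ip{\xi_n}{e_n}$. Summing, we get
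\[
\sum\ip{\xi_0}{e_n}\leq\varphi(v_N)-\varphi(u_0)\leq\sum\ip{f_n-d_n}{e_n}.
\]
Finally, \eqref{eq:wn} yields $\sum d_ne_n=\sum(e_n^2+s_n)+\lambda|w_N|$.
\end{proof}

\begin{corollary}\label{c:weak}
One has $\lambda\sum\nu(\{|d_n|>\lambda\})\leq\sum\|F_n\|_1$.
\end{corollary}

\begin{proof}
By Lemma \ref{l:back} it is enough to show that $e_n^2+s_n\geq\lambda^2$ wherever $|d_n|>\lambda$. This is clear if $|e_n|=\lambda$. Otherwise $w_{n-1}=e_n-d_n$. If $d_n<-\lambda$, then $w_{n-1}>\lambda+e_n>0$, so $s_n=w_{n-1}(\lambda-e_n)\geq\lambda^2-e_n^2$. The case $d_n>\lambda$ is symmetric.
\end{proof}

The next estimate compares the velocity with its average.

\begin{proposition}\label{p:R}
Let $q\in(1,2)$. There is a constant $C_0\geq1$, depending only on $q$, such that with $D=(u_N-u_0)/N$,
\begin{equation}\label{eq:R}
\frac1N\sum\|d_n\|_q^q-\|D\|_q^q\leq C_0\Big(\frac1N\sum\|f_n-\xi_0\|_q^q-\|D\|_q^q\Big).
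\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi_\lambda(s)=\max_{|e|\leq\lambda}(se-\frac12e^2)$. The maximum is attained at $e=T_\lambda(s)$. Since $1<q<2$, we have $\int_0^\infty\Phi_\lambda(s)\lambda^{q-3}d\lambda=c_q|s|^q$ with $c_q\in(0,\infty)$.

Put $k=T_\lambda(D)$. Then $\Phi_\lambda(D)=kD-\frac12k^2$ and $\lambda|w_N|\geq kw_N=k(ND-\sum e_n)$. Hence
\[
\sum\big(\tfrac12e_n^2+s_n\big)+\lambda|w_N|-N\Phi_\lambda(D)\geq\sum\big(s_n+\tfrac12(e_n-k)^2\big).
\]
Using Lemma \ref{l:back} and $F_ne_n\leq\frac12e_n^2+\Phi_\lambda(F_n)$, we obtain
\begin{equation}\label{eq:Rlevel}
\sum\int_S\big(s_n+\tfrac12(e_n-k)^2\big)d\nu\leq\int_S\Big(\sum\Phi_\lambda(F_n)-N\Phi_\lambda(D)\Big)d\nu.
\end{equation}

Let $z_n=d_n-D$. We claim that
\[
s_n+\tfrac12(e_n-k)^2\geq\tfrac18z_n^2\qquad\text{wherever }\lambda\geq2(|D|+|z_n|).
\]
At such points $k=D$, and the claim is clear if $|e_n-D|\geq|z_n|/2$. Otherwise $|e_n|\leq\lambda/2$, so $w_n=0$ and $z_n=e_n-D-w_{n-1}$. Then $|w_{n-1}|\geq|z_n|/2$ and $s_n\geq\frac\lambda2|w_{n-1}|\geq z_n^2/2$, which proves the claim.

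Multiply \eqref{eq:Rlevel} by $\lambda^{q-3}$ and integrate over $\lambda>0$. The integrand on the left is nonnegative, so the claim gives
\[
\sum\int_S z_n^2(|D|+|z_n|)^{q-2}d\nu\lesssim\sum\|F_n\|_q^q-N\|D\|_q^q.
\]
In particular, the right-hand side is nonnegative. Now \eqref{eq:R} follows from $\sum z_n=0$ and the elementary inequality
\[
|a+z|^q-|a|^q-q|a|^{q-1}\mathrm{sign}(a)\,z\lesssim z^2(|a|+|z|)^{q-2},\qquad a,z\in\R.\qedhere
\]
\end{proof}

\subsection{Averaging over scales}
By density, \eqref{eq:R} holds for all discrete solutions in $X=L^q(S)$. To replace $C_0$ by $1+\eps$, we apply it on many time scales and let the error terms telescope.

\begin{proof}[Proof of Theorem \ref{t:Mq} for $q<2$]
\textit{Step 1: Reduction.}
Let $L\geq3$ be an integer, $N_0=L^{2L+1}$ and $\delta=1/(2LN_0)$. We will prove that
\begin{equation}\label{eq:goal}
\|\xi_0\|\leq\kappa\ \text{ and }\ \sum\|f_n\|^q\leq N(\delta\kappa)^q\quad\Longrightarrow\quad\sum\|d_n\|^q\leq\big(1+O(L^{-1/q})\big)N\kappa^q.
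\end{equation}
Then $(M_q)$ follows by taking $L$ large and $\kappa=\|\xi_0\|+\delta^{-1}N^{-1/q}\|f\|_{\ell^q(X)}$. We only use \eqref{eq:R} and $m$-accretivity. Both are unchanged if the norm is multiplied by a constant, so we may assume $\kappa=1$.

Continue the solution with $f_n=0$ for $n>N$. By H\"older's inequality, $\sum\|f_n\|\leq\delta N$. Apply \eqref{eq:contr} to $(u_n)$ and the constant solution $u_0$, and then to $(u_n)$ and $(u_{n+h})$. This gives
\begin{equation}\label{eq:coarse}
\|u_{a+h}-u_a\|\leq h+3\delta N,\qquad a,h\geq0.
\end{equation}
If $N<N_0$, then \eqref{eq:goal} follows by taking $h=1$. So let $N\geq N_0$, and put $h_j=L^{2j}\lfloor N/N_0\rfloor$ for $j=0,\dots,L$. Then $h_L\leq N/L$ and $\delta N\leq h_0/L$. Therefore
\begin{equation}\label{eq:small}
\sum\|f_n\|\leq\frac{h_0}L,\qquad\sum\|f_n\|^q\leq\frac{h_0}L,\qquad D_j(a):=\frac{\|u_{a+h_j}-u_a\|}{h_j}\leq1+\frac3L.
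\end{equation}

\textit{Step 2: One window.}
Fix $a\geq0$ and $1\leq j\leq L$. Put $\sigma=Lh_{j-1}=h_j/L$, $y=J_\sigma u_a$ and $\eta=(u_a-y)/\sigma\in Ay$. By Lemma \ref{l:res} with $h=h_{j-1}$, together with \eqref{eq:coarse} and \eqref{eq:small},
\[
\|\eta\|\leq D_{j-1}(a)+5/L.
\]
By Lemma \ref{l:merge} there is a discrete solution $\wt u$ which starts from $y$ at time $a$ and equals $u$ from time $a+\sigma$ on. Its forcing $\wt f$ differs from $f$ at no more than $\sigma$ indices, and by at most $\|\eta\|$ at each of them. Hence
\[
\Big(\frac1{h_j}\sum_{n=a+1}^{a+h_j}\|\wt f_n-\eta\|^q\Big)^{1/q}\leq D_{j-1}(a)+O(L^{-1/q}).
\]
Moreover, $\|\wt u_{a+h_j}-y\|/h_j=D_j(a)+O(1/L)$, because $\|u_a-y\|=h_j\|\eta\|/L$. We apply \eqref{eq:R} to $\wt u$ on this window and use $D_j(a)\leq1+3/L$. The result is
\begin{equation}\label{eq:window}
\frac1{h_j}\sum_{n=a+\sigma+1}^{a+h_j}\|d_n\|^q\leq1+C_0\big(D_{j-1}(a)^q-D_j(a)^q\big)+O(L^{-1/q}).
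\end{equation}

\textit{Step 3: Averaging.}
Sum \eqref{eq:window} over $a=0,\dots,N-1$. Every $n$ with $h_L<n\leq N$ occurs $h_j-\sigma=(1-\frac1L)h_j$ times on the left. Next take the average over $j=1,\dots,L$. The differences telescope, and we get
\[
\Big(1-\frac1L\Big)\sum_{n=h_L+1}^N\|d_n\|^q\leq N\Big(1+\frac{C_0(1+3/L)^q}{L}+O(L^{-1/q})\Big).
\]
For the remaining indices, \eqref{eq:R} and \eqref{eq:small} give
\[
\sum_{n=1}^{h_L}\|d_n\|^q\leq C_0\sum_{n=1}^{h_L}\|f_n-\xi_0\|^q=O(N/L).
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Extrapolation of the time integrability}\label{s:extra}

The following result takes the place of the Calder\'on--Zygmund argument of the linear theory. It holds in every Banach space.

\begin{theorem}\label{t:extra}
Let $p,q\in(1,\infty)$, and let $A$ be $m$-accretive with property $(M_q)$. Then all discrete solutions satisfy
\[
\|d\|_{\ell^p(X)}\leq C\big(N^{1/p}\|\xi_0\|+\|f\|_{\ell^p(X)}\big),
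\]
where $C$ depends only on $p$, $q$ and the constants in $(M_q)$.
\end{theorem}

\begin{proof}
In this proof implicit constants may also depend on those in $(M_q)$. Put $g_n=\|\xi_n\|$. The case $p=q$ is clear.

\textit{Step 1: The case $p>q$.}
Fix $\kappa\in(1,\frac p{p-q})$. Since $\xi_n=f_n-d_n$, property $(M_q)$ on the interval $[a,b]$ gives
\[
\sum_{n=a+1}^bg_n^q\leq\kappa(b-a)g_a^q+C_\kappa\sum_{n=a+1}^b\|f_n\|^q,\qquad0\leq a<b\leq N.
\]
Let $\lambda>g_0$. The set $\{n:g_n>\lambda\}$ is a disjoint union of blocks $\{a+1,\dots,b\}$ with $g_a\leq\lambda$. Summing over the blocks, we find
\[
\sum_{n:\,g_n>\lambda}(g_n^q-\kappa\lambda^q)\leq C_\kappa\sum_{n:\,g_n>\lambda}\|f_n\|^q.
\]
Multiply by $\lambda^{p-q-1}$ and integrate over $(g_0,\infty)$. This yields
\[
\Big(\frac1{p-q}-\frac\kappa p\Big)\sum_{n:\,g_n>g_0}g_n^p\leq\frac1{p-q}\sum\big(g_0^{p-q}g_n^q+C_\kappa\|f_n\|^qg_n^{p-q}\big).
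\]
The factor on the left is positive, and the remaining indices contribute at most $Ng_0^p$ to $\sum g_n^p$. Young's inequality now gives $\sum g_n^p\lesssim Ng_0^p+\sum\|f_n\|^p$. The estimate for $d=f-\xi$ follows.

\textit{Step 2: The case $p<q$.}
Let
\[
M_n=\max_{1\leq k\leq n}\frac1{n-k+1}\sum_{j=k}^n\|f_j\|,\qquad M_0=0,\qquad m_n=\max\{M_{n-1},M_n\}.
\]
Fix $\lambda>0$. We construct a discrete solution $\wt u$ that follows $u$ with forcing of norm at most $\lambda$. Set $\wt u_0=u_0$, and recursively
\[
z_n=u_{n-1}+f_n-\wt u_{n-1},\qquad\wt f_n=\frac{\lambda z_n}{\max\{\lambda,\|z_n\|\}},\qquad\wt u_n=J_1(\wt u_{n-1}+\wt f_n).
\]
By \eqref{eq:contr},
\[
\|u_n-\wt u_n\|\leq(\|z_n\|-\lambda)_+\leq\big(\|u_{n-1}-\wt u_{n-1}\|+\|f_n\|-\lambda\big)_+.
\]
By induction, $\|u_n-\wt u_n\|\leq\max_{1\leq k\leq n}\big(\sum_{j=k}^n(\|f_j\|-\lambda)\big)_+$, which vanishes if $M_n\leq\lambda$. So $m_n\leq\lambda$ implies $\wt d_n=d_n$ and $\wt f_n=f_n$. In all cases $\|\wt f_n\|\leq\min\{m_n,\lambda\}$. Property $(M_q)$ for $\wt u$ and Chebyshev's inequality give
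\[
\#\{n:\|d_n\|>\lambda\}\lesssim\#\{n:m_n>\lambda\}+\lambda^{-q}\Big(Ng_0^q+\sum\min\{m_n,\lambda\}^q\Big).
\]
We use this for $\lambda>g_0$, and the trivial bound $N$ for $\lambda\leq g_0$. Integration against $\lambda^{p-1}d\lambda$ shows that $\sum\|d_n\|^p\lesssim Ng_0^p+\sum m_n^p$. The Hardy--Littlewood inequality completes the proof.
\end{proof}

\section{Traces and weights}\label{s:trace}

In this section we assume (H) or (D) and use the notation of Theorem \ref{t:main}. We need the Hardy--Young inequality: for measurable $h\geq0$,
\begin{equation}\label{eq:Hardy}
\int_0^T\sigma^{\gamma-p}\Big(\int_0^\sigma h\,dt\Big)^pd\sigma\leq\theta^{-p}\int_0^Tt^\gamma h(t)^p\,dt.
\end{equation}
Note also that $[x]_{\theta,p}^p=\int_0^T\sigma^{\gamma-p}K(\sigma,x)^p\,d\sigma$.

\subsection{Traces at the origin}
The following is the argument of \cite[Section 4]{ALV}, with the second space of the couple replaced by the graph of $A$.

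\begin{lemma}\label{l:trace}
Let $u',\xi\in E$ with $\xi\in Au$ a.e. Then $[u(0)]_{\theta,p}\leq\theta^{-1}\|u'\|_E+\|\xi\|_E$.
\end{lemma}

\begin{proof}
The decomposition $u(0)=u(\sigma)-\int_0^\sigma u'\,dt$ shows that $K(\sigma,u(0))\leq\int_0^\sigma\|u'\|\,dt+\sigma\|\xi(\sigma)\|$ for a.e.\ $\sigma$. Now apply \eqref{eq:Hardy}.
\end{proof}

The converse rests on a local estimate at a single scale.

\begin{lemma}\label{l:local}
Let $\sigma>0$, $u_0\in\overline{\Do(A)}$ and $f\in L^p(0,2\sigma;X)$. Then the mild solution belongs to $W^{1,p}(\sigma,2\sigma;X)$, and
\[
\|u'\|_{L^p(\sigma,2\sigma;X)}\lesssim\|f\|_{L^p(0,2\sigma;X)}+\sigma^{\frac1p-1}K(\sigma,u_0).
\]
\end{lemma}

\begin{proof}
Let $(y,\eta)\in A$, and consider the scheme of Subsection \ref{ss:accr} with $N=2m$ and $\tau=\sigma/m$. By Lemma \ref{l:merge}, there is a discrete solution for $\tau A$ which starts from $y$ and merges with $(u_n)$ after $m$ steps. The operator $\tau A$ again satisfies (H) or (D). So we may apply Theorems \ref{t:Mq} and \ref{t:extra} to this solution with $\xi_0=\tau\eta$, and get
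\[
\Big(\sum_{n=m+1}^{2m}\|d_n\|^p\Big)^{1/p}\lesssim m^{1/p}\tau\|\eta\|+\|(f_n)\|_{\ell^p(X)}+m^{\frac1p-1}\|u_0-y\|.
\]
Multiplying by $\tau^{\frac1p-1}$ and using H\"older's inequality, we obtain
\[
\|u_\tau'\|_{L^p(\sigma,2\sigma;X)}\lesssim\|f\|_{L^p(0,2\sigma;X)}+\sigma^{\frac1p-1}\big(\|u_0-y\|+\sigma\|\eta\|\big).
\]
Since $u_\tau\to u$ uniformly and $L^p(\sigma,2\sigma;X)$ is reflexive, the same bound holds for $u'$. Take the infimum over $(y,\eta)$.
\end{proof}

\subsection{Proofs of the main results}
The passage from local estimates to power weights has linear precedents in \cite{St,PS}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\gamma<p-1$, functions in $E$ are integrable on bounded subintervals of $(0,T)$. We extend $f$ by zero beyond $T$.

\textit{Step 1: Sufficiency.}
Let $[u_0]_{\theta,p}<\infty$. By \eqref{eq:contrc}, $K(\sigma,u(\sigma))\leq2K(\sigma,u_0)+\int_0^\sigma\|f\|\,dt$. Lemma \ref{l:local}, applied to $u(\sigma+\cdot)$, therefore gives
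\[
\int_{2\sigma}^{3\sigma}\|u'\|^p\,dt\lesssim\int_\sigma^{3\sigma}\|f\|^p\,dt+\sigma^{1-p}\Big(K(\sigma,u_0)+\int_0^\sigma\|f\|\,dt\Big)^p.
\]
Multiply by $\sigma^{\gamma-1}$ and integrate over $\sigma\in(0,T/2)$. Fubini's theorem and \eqref{eq:Hardy} yield $\|u'\|_E\lesssim\|f\|_E+[u_0]_{\theta,p}$. Since $u$ is continuous and $u'$ is integrable near $0$, $u$ is locally absolutely continuous on $[0,T)$. Thus $\xi=f-u'\in Au$ a.e., and `$\lesssim$' in \eqref{eq:main} holds.

\textit{Step 2: Necessity.}
If $u'\in E$, then $\xi=f-u'$ belongs to $E$ and $\xi\in Au$ a.e. Lemma \ref{l:trace} gives $[u_0]_{\theta,p}<\infty$ and `$\gtrsim$' in \eqref{eq:main}.

\textit{Step 3: Proof of \eqref{eq:maintrace}.}
Let $T=\infty$ and $\gamma\geq0$. For $h\in E$ and $t>0$, both $\|h(t+\cdot)\|_E$ and $t^{\gamma/p}\|h(t+\cdot)\|_{L^p(\R_+;X)}$ are at most $\|h\|_E$. Apply Lemma \ref{l:trace} to $u(t+\cdot)$, once with the weight exponent $\gamma$ and once with the exponent $0$, and use \eqref{eq:main}.
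\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weak}]
Fix $T<\infty$, and let $u_\tau$ be as in Subsection \ref{ss:accr} with $X=L^2(S)$. Apply Corollary \ref{c:weak} to $\tau\varphi$ at level $\tau\lambda$ with $\xi_0=0$. This shows that the set $\{|u_\tau'|>\lambda\}\subseteq(0,T)\times S$ has measure at most $\lambda^{-1}\|f\|_{L^1}$.

The first inequality in \eqref{eq:energy} gives
\[
\int_0^T\|u_\tau'\|_2^2\,dt\leq\int_0^T\ip{f}{u_\tau'}\,dt-\varphi(u_\tau(T)).
\]
Hence $u_\tau'\to u'$ weakly in $L^2((0,T)\times S)$. By lower semicontinuity and the chain rule \cite[Lemme 3.3]{Br73},
\[
\limsup_{\tau\to0}\int_0^T\|u_\tau'\|_2^2\,dt\leq\int_0^T\ip{f}{u'}\,dt-\varphi(u(T))=\int_0^T\|u'\|_2^2\,dt.
\]
So the convergence is strong, and a subsequence converges a.e. Apply Fatou's lemma and let $T\to\infty$.
\end{proof}

\section{Applications to degenerate parabolic equations}\label{s:appl}

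For simplicity we take $u_0=0$ and $\gamma=0$. Let $\Dom\subseteq\R^d$ be a bounded open set.

\subsection{Integral functionals}
Let $G:\Dom\times\R^d\to[0,\infty)$ be measurable in $x$ and convex in $z$, with $G(x,0)=0$. Put $\varphi_0(u)=\int_\Dom G(x,\nabla u)\,dx$ for compactly supported Lipschitz functions $u$, and $\varphi_0(u)=\infty$ otherwise. By the chain rule there is a measurable $\vartheta:\Dom\to[0,1]$ such that
\[
\nabla\big(u-\beta(u-v)\big)=(1-\vartheta)\nabla u+\vartheta\nabla v,\qquad\nabla\big(v+\beta(u-v)\big)=\vartheta\nabla u+(1-\vartheta)\nabla v.
\]
Hence $\varphi_0$ satisfies \eqref{eq:BP} by convexity. Since $(u,v)\mapsto\beta(u-v)$ is continuous on $L^2(\Dom)\times L^2(\Dom)$, the inequality passes to the lower semicontinuous envelope $\varphi$ of $\varphi_0$. Thus $\varphi$ is a Dirichlet functional, and Theorems \ref{t:main} and \ref{t:weak} apply. No regularity of $\Dom$ is needed, and no growth or ellipticity condition on $G$.

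\begin{example}[The $r$-Laplace equation]
Let $G(x,z)=|z|^r/r$ with $r\in(1,\infty)$. For all $p,q\in(1,\infty)$, the solution of \eqref{eq:rLap} satisfies
\[
\|\partial_tu\|_{L^p(\R_+;L^q(\Dom))}\leq C_{p,q}\|f\|_{L^p(\R_+;L^q(\Dom))},
\]
with $C_{p,q}$ independent of $r$, $d$ and $\Dom$. For $q\geq2$ this concerns the usual solution in $L^2(\Dom)$. For $q<2$, $u$ is the limit of such solutions when $f$ is approximated by bounded functions. For $r=1$ we obtain the same estimate for the total variation flow.

If $\Dom$ is convex and $r>1$, then by \cite{CM18} the flux $V=|\nabla u|^{r-2}\nabla u$ satisfies $\|V(t)\|_{W^{1,2}(\Dom)}\leq C\|\operatorname{div}V(t)\|_{L^2(\Dom)}$. Therefore $f\in L^p(\R_+;L^2(\Dom))$ implies $V\in L^p(\R_+;W^{1,2}(\Dom))$. For $p=2$ this is due to \cite{CM20}.
\end{example}

\begin{remark}
The same convexity argument covers Neumann boundary conditions, nonlocal energies $\iint\psi(u(x)-u(y))k(x,y)\,dx\,dy$ with $k\geq0$ and $\psi\geq 0$ convex with $\psi(0)=0$, and obstacle constraints $u\geq\chi$ with $\chi\leq0$.
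\end{remark}

\subsection{Filtration equations}

\begin{example}[Porous medium equation and Stefan problem]
Let $\Dom$ be smooth, and let $b$ be a surjective maximal monotone graph in $\R$ with $0\in b(0)$. By \cite{Br71}, the problem
\[
\partial_tu-\Delta w=f,\qquad w\in b(u),\qquad w|_{\partial\Dom}=0,
\]
is the gradient flow of a convex functional on $H^{-1}(\Dom)$. Theorem \ref{t:main} in the setting (H) gives, for all $p\in(1,\infty)$,
\[
\|\nabla w\|_{L^p(\R_+;L^2(\Dom))}\leq C_p\|f\|_{L^p(\R_+;H^{-1}(\Dom))}.
\]
\end{example}

\begin{remark}
The endpoints $p,q\in\{1,\infty\}$ cannot be included in Theorem \ref{t:main}, as the heat equation shows. The gradient structure is needed as well: the translation group is order preserving and contractive on every $L^q(\R)$, but it does not have maximal regularity. The setting (H) includes systems. The setting (D) is scalar, and we do not know whether the case $q\neq2$ extends to the $r$-Laplace system.
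\end{remark}

\end{document}
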